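\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem*{cthm}{Theorem}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\spec}{Spec}
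\title{Crepant Resolutions of Compound Du Val Singularities in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that all crepant resolutions of a variety with compound Du Val (cDV) singularities, commutative or noncommutative, are derived equivalent. This settles the conjectures of Bondal--Orlov and Van den Bergh for such varieties, in every dimension and every ADE type, with no projectivity hypothesis. The equivalences are explicit: for two commutative resolutions, the kernel is the structure sheaf of the closure of the graph. The main step is local. On a minimal model of a cDV singularity, the reflexive pullback of any modifying module is a vector bundle without higher self-extensions. As an application, all minimal models and maximal modification algebras of a complete local cDV singularity are derived equivalent, and the singularity has a noncommutative crepant resolution exactly when it has a commutative one.

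We work over the complex numbers throughout.
\end{abstract}

\section{Introduction}
\subsection{Goals of this paper}
The homological theory of crepant resolutions is well developed for threefolds. We carry it to arbitrary dimension for singularities that have a Du Val surface section. There are three things to do:
\begin{enumerate}
\item Compare two commutative crepant resolutions, without assuming that they are projective or that a chain of flops joins them.
\item Compare noncommutative crepant resolutions with commutative ones, and with each other.
\item When no crepant resolution exists, compare the substitutes for one: minimal models and maximal modification algebras.
\end{enumerate}
All three reduce to a statement about vector bundles on a three-dimensional slice of a minimal model.

\subsection{Derived categories of crepant resolutions}
Let $X$ be a normal Gorenstein variety. A \emph{crepant resolution} is a proper birational map $f:Y\to X$ from a smooth variety with $K_Y=f^*K_X$. A \emph{noncommutative crepant resolution} (NCCR) is an algebra $\A=\sEnd(\N)$, for $\N$ a nonzero reflexive sheaf, which is Cohen--Macaulay and locally of finite global dimension. We write $D^b$ for bounded coherent derived categories.

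\begin{conj}[Bondal--Orlov \cite{BO}, Van den Bergh \cite{VdB2}]
All crepant resolutions of $X$, commutative and noncommutative, are derived equivalent.
\end{conj}

For projective resolutions of terminal threefolds this is due to Bridgeland \cite{Br} and Van den Bergh \cite{VdB2}. For two NCCRs in dimension three it is due to Iyama--Reiten and Iyama--Wemyss \cite{IR,IW1}. In any dimension, Van den Bergh \cite{VdB1} attaches an equivalence to the flop of a projective small contraction with one-dimensional fibres, provided the base has hypersurface singularities of multiplicity two. Chaining such equivalences does not reach non-projective resolutions or general NCCRs.

\begin{defi}
A \emph{cDV ring} is a complete local Noetherian $\mathbb C$-algebra $(R,\m)$, of dimension $d\ge2$ and with residue field $\mathbb C$, having a regular sequence $t_1,\dots,t_{d-2}\in\m$ whose quotient is regular or a Du Val singularity. A variety is \emph{cDV} if its completions at closed points are cDV rings.
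\end{defi}

\begin{thm}\label{global}
The conjecture holds for every cDV variety $X$. More precisely:
\begin{enumerate}
\item Let $Y,Y'$ be crepant resolutions. Let $W\subset Y\times_XY'$ be the reduced closure of the graph of $Y\dashrightarrow Y'$, with projections $q,q'$. Then $Rq_*Lq'^*:D^b(Y')\to D^b(Y)$ is an equivalence.
\item Let $f:Y\to X$ be a crepant resolution and $\A=\sEnd(\N)$ an NCCR. Then $\V=(f^*\N)^{\vee\vee}$ is a vector bundle, and $Rf_*\sHom(\V,-):D^b(Y)\to D^b(\A)$ is an equivalence.
\item Let $\A=\sEnd(\N)$ and $\A'=\sEnd(\N')$ be NCCRs. Then derived tensor product with $\sHom(\N,\N')$ is an equivalence $D^b(\A')\to D^b(\A)$.
\end{enumerate}
\end{thm}

\noindent Kernels of the kind in (1) are familiar from threefold flops \cite{Ch} and from the Grothendieck--Springer resolution \cite{BR}. We make no claim about singularities that are not cDV, or about resolutions twisted by a Brauer class.

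\subsection{Modifying modules}
Let $R$ be a cDV ring. All modules are finitely generated, and MCM means maximal Cohen--Macaulay. Following \cite{IW2}, a reflexive module $N$ is \emph{modifying} if $\End_R(N)$ is MCM. It is \emph{maximal modifying} if, in addition, $N\oplus N'$ is modifying only for $N'\in\add N$. In that case $\End_R(N)$ is a \emph{maximal modification algebra}. Every NCCR is one \cite[Proposition 4.5]{IW2}.

Iyama and Wemyss \cite{IW2,IW3} related these algebras to minimal models in dimension three. The closest result in higher dimension is recent, and covers type $A$.

\begin{cthm}[Tomonaga \cite{To}]
Let $S$ be a complete regular local ring and $g\in S$ a nonzero nonunit. All maximal modification algebras of $S[[u,v]]/(uv-g)$ are derived equivalent, to each other and to the crepant models given by maximal flags of divisors of $g$.
\end{cthm}

The proof in \cite{To} classifies the modifying modules, whose indecomposable summands turn out to have rank one. In types $D$ and $E$ they can have higher rank. We prove the following for all types, without a classification. Minimal models and (pre)tilting bundles are recalled in Section \ref{prelim}.

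\begin{thm}\label{pullback}
Let $f:Y\to\spec R$ be a minimal model of a cDV ring, and $N$ a modifying module. Then $\V_N:=(f^*N)^{\vee\vee}$ is a pretilting vector bundle with endomorphism algebra $\End_R(N)$. It is tilting if and only if $N$ is maximal modifying.
\end{thm}

\begin{cor}\label{mma}
All minimal models and all maximal modification algebras of a cDV ring $R$ are derived equivalent. Moreover, $R$ has an NCCR if and only if $\spec R$ has a crepant resolution.
\end{cor}

To pass from rings to varieties we need equivalences that involve no choices. These come from the next result, which verifies the depth criterion of \cite{IW1} for cDV rings.

\begin{thm}\label{bimodule}
Let $N,N'$ be maximal modifying modules over a cDV ring. Then $\Hom_R(N,N')$ is a tilting $\End_R(N)$-module of projective dimension at most one, with endomorphism algebra $\End_R(N')$.
\end{thm}

We cut $Y$ down to a threefold that still contains the whole closed fibre. The threefold is in general singular, but a theorem of Dao \cite{Dao} forces the sheaves we care about to be locally free on it. We then lift them back to $Y$. The return from the slice is a Grothendieck--Lefschetz argument governed by $H^1(\sEnd)$, in the spirit of \cite{SGA2,Ces}.

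\section{Preliminaries}\label{prelim}
Until Section \ref{sec:global}, $R$ is a cDV ring of dimension $d$ and $X=\spec R$. We write $X_k=V(t_1,\dots,t_{d-k})$ for $2\le k\le d$. Each $X_k$ is normal and Gorenstein, because $X_2$ is.

\subsection{Crepant models}
We use resolution of singularities \cite{Te} and Grauert--Riemenschneider vanishing \cite{Mu} for integral schemes $V$ of finite type over $R$. The latter says that $R^ih_*\omega_{\tilde V}=0$ for $i>0$ and any resolution $h:\tilde V\to V$. By duality it yields Kempf's criterion: if $V$ is Cohen--Macaulay and $h_*\omega_{\tilde V}=\omega_V$, then $V$ is normal with rational singularities.

\begin{defi}
A \emph{crepant model} is a proper birational map $f:Y\to X$, with $Y$ normal and Gorenstein, such that a generator of $\omega_X$ generates $\omega_Y$. It is a \emph{minimal model} if $Y$ is $\mathbb Q$-factorial and terminal.
\end{defi}

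The next lemma shows that $X$ is canonical, so minimal models exist by \cite{LM}. Terminality will only be used to know that $Y$ is regular in codimension two. The lemma is the usual inversion of adjunction argument of Elkik and Stevens \cite{El,St}.

\begin{lm}\label{slices}
Each $X_k$ has rational singularities. For any crepant model $Y\to X$, the scheme $Y_k=Y\times_XX_k$ is a crepant model of $X_k$ with rational singularities.
\end{lm}
\begin{proof}
Write $X_k=V(t)\subset X_{k+1}$ and suppose $X_k$ has rational singularities. Let $\sigma$ generate $\omega_{X_{k+1}}$. Take any resolution $h:\tilde X\to X_{k+1}$ on which the strict transform $D$ of $X_k$ is regular. As $R^1h_*\omega_{\tilde X}=0$, the residue map
$$h_*\omega_{\tilde X}(D)\longrightarrow h_*\omega_D=\omega_{X_k}$$
is onto. Its source is a submodule of $t^{-1}\omega_{X_{k+1}}$, so by Nakayama's lemma $\sigma/t$ is a section of $\omega_{\tilde X}(D)$. In particular $\sigma$ is regular on $\tilde X$. By Kempf's criterion and ascending induction, all the $X_k$ have rational singularities, and so do their crepant models.

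Now suppose $Y_{k+1}$ is a crepant model, and choose $\tilde X$ to dominate it. Since $\sigma$ generates $\omega_{Y_{k+1}}$, the divisor of $t$ on $Y_{k+1}$ is the strict transform of $X_k$, with multiplicity one. So $Y_k$ is integral, Gorenstein and birational to $X_k$. The residue of $\sigma/t$ generates both $\omega_{Y_k}$ and $\omega_{X_k}$, and it is regular on $D$. By Kempf's criterion $Y_k$ is normal, and hence is a crepant model. Descending induction finishes the proof.
\end{proof}

Fix a minimal model $f:Y\to X$, with closed fibre $E$. Since $E$ lies in the surface $Y_2$, it has dimension at most one, and therefore so does every fibre. Thus coherent cohomology vanishes in degrees $\ge2$, and $H^1$ is right exact and commutes with base change. An ample line bundle on $E$ lifts to $Y$, so $f$ is projective. We have $Rf_*\oo_Y=\oo_X$. For a vector bundle $\G$ on $Y_k$, or on the preimage of an open subset of $X_k$, duality reads
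\begin{equation}\label{duality}
Rf_*\G^\vee\cong R\sHom(Rf_*\G,\oo_{X_k}).
\end{equation}

\subsection{Threefold slices}
Call a closed subset of $X$ \emph{thin} if it has codimension at least three. The preimage of a thin set has codimension at least two in $Y$. When $d\ge3$ we put
$$I=(t_1,\dots,t_{d-3}),\qquad U=X_3\setminus\{\m\},\qquad Z=Y_3,\qquad Z^\circ=Z\setminus E=f^{-1}(U).$$
By Lemma \ref{slices}, the generators of $I$ form a regular sequence on $\oo_Y$ along $Z$.

\begin{lm}\label{thin}
A closed subset of $X$ disjoint from $U$ is thin. Conversely, given a thin set $B$, the $t_i$ can be chosen so that $B\cap U=\emptyset$.
\end{lm}
\begin{proof}
The first claim is Krull's height theorem. For the second, isolated complete intersection singularities are finitely determined, so we may change each $t_i$ by an element of $\m^n$, for a fixed large $n$. By prime avoidance we can successively arrange that $t_i$ vanishes on no positive-dimensional component of $B\cap V(t_1,\dots,t_{i-1})$. After $d-3$ steps only the closed point can remain.
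\end{proof}

\subsection{Tilting bundles}
A vector bundle $\V$ is \emph{pretilting} if $\Ext^{>0}(\V,\V)=0$. It is \emph{tilting} if it also generates the perfect complexes. Then $R\Hom(\V,-)$ is an equivalence onto $D^b(\End\V)$, matching the perfect complexes on the two sides. By Van den Bergh \cite[\S3.2]{VdB1}, $Y$ has a globally generated tilting bundle $\PP$ with $\oo_Y$ as a summand.

If $\V$ is pretilting, then $\End(\V)$ is MCM by (\ref{duality}). The Koszul complex then shows that $\V|_Z$ is pretilting, with endomorphism algebra $\End(\V)/I\End(\V)$. Tilting bundles stay tilting on $Z$ and over localizations of $R$, since pullback along an affine map preserves generators. The following standard lemma holds in all these settings. Its second part is Bongartz's construction.

\begin{lm}\label{tilt}
\begin{enumerate}
\item If $\V$ is tilting and $\V\oplus\V'$ is pretilting, then $\V'\in\add\V$.
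\item Every pretilting bundle is a summand of a tilting bundle.
\end{enumerate}
\end{lm}
\begin{proof}
(1) Over $\Lambda=\End(\V)$, the complex $R\Hom(\V,\V')$ is a module of finite projective dimension with $\Ext^{>0}_\Lambda(-,\Lambda)=0$. So it is projective.

(2) Let $\V$ be pretilting. Twisting $\PP$ by a sufficiently negative line bundle gives a tilting bundle $\Q$ with $\Ext^1(\Q,\V)=0$. Generators of $\Ext^1(\V,\Q)$ define an extension $0\to\Q\to\B\to\V^{r}\to0$ with $\Ext^1(\V,\B)=0$. The long exact sequences give $\Ext^1(\B,\V)=\Ext^1(\Q,\B)=0$, and then $\Ext^1(\B,\B)=0$. So $\V\oplus\B$ is pretilting, and it generates $\Q$.
\end{proof}

\section{Bundles on the punctured slice}
In this section $d\ge3$. We show that a rigid bundle on $Z^\circ$ extends across $E$, under a condition on its determinant, and that it comes from at most one reflexive sheaf on $Y$. The local input is the following.

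\begin{cthm}[Dao \cite{Dao}]
Let $A$ be a local hypersurface of dimension three. Let $V$ be a reflexive $A$-module that is locally free on the punctured spectrum, and whose determinant is torsion in the Picard group of the punctured spectrum. If $\End_A(V)$ is MCM, then $V$ is free.
\end{cthm}

Write $j:Z^\circ\to Z$ for the inclusion. As $Z$ is normal and $E$ has codimension at least two in it, $j_*$ takes vector bundles to coherent reflexive sheaves.

\begin{lm}\label{extend}
Let $\W^\circ$ be a vector bundle on $Z^\circ$ with $H^1(Z^\circ,\sEnd\,\W^\circ)=0$. Suppose that a positive power of $\det\W^\circ$ extends to a line bundle on $Z$. Then $\W=j_*\W^\circ$ is a pretilting vector bundle.
\end{lm}
\begin{proof}
Put $\G=\sEnd\,\W=j_*\sEnd\,\W^\circ$. Its local cohomology sheaves $\mathcal H^i_E(\G)$ vanish for $i\le1$, and $\mathcal H^2_E(\G)=R^1j_*\sEnd\,\W^\circ$. The Leray spectral sequence of $j$ gives an exact sequence
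$$0\to H^1(Z,\G)\to H^1(Z^\circ,\G)\to H^0\big(Z,\mathcal H^2_E(\G)\big)\to H^2(Z,\G)=0.$$
So $H^1(Z,\G)=0$, and $\mathcal H^2_E(\G)$ has no nonzero global section. Let $y\in E$ be a closed point. The group $H^2_y(\G)$ consists of the sections of $\mathcal H^2_E(\G)$ supported at $y$, so it is zero. Hence $\G_y$ has depth three.

We check the other hypotheses of Dao's theorem for $A=\oo_{Z,y}$ and $V=\W_y$. The Cartier divisor $Y_2\subset Z$ is a surface with rational Gorenstein singularities, so its embedding dimension is at most three. Thus $A$ is a hypersurface. At the generic point of a curve in $E$ the normal surface $Y_2$ is regular. There $Z$ is regular of dimension two, and the reflexive sheaf $\W$ is free. So $V$ is locally free on the whole punctured spectrum of $A$. A power of its determinant is trivial away from $E$, and hence trivial, by normality.

Therefore $\W_y$ is free. Every closed point of $Z$ lies on $E$, so $\W$ is a vector bundle.
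\end{proof}

\begin{lm}\label{lefschetz}
Let $\F,\F'$ be reflexive sheaves on $Y$ that are locally free at the points of $Z^\circ$. Suppose both restrict on $Z^\circ$ to the same bundle $\W^\circ$, and that $H^1(Z^\circ,\sEnd\,\W^\circ)=0$. Then $\F\cong\F'$.
\end{lm}
\begin{proof}
Put $\mathcal H=\sHom(\F,\F')$, $H=H^0(Y,\mathcal H)$ and $H_n=H^0(Z^\circ,\mathcal H/I^n\mathcal H)$. Along $Z^\circ$, the sheaf $I^n\mathcal H/I^{n+1}\mathcal H$ is a sum of copies of $\sEnd\,\W^\circ$, indexed by the monomials of degree $n$ in $t_1,\dots,t_{d-3}$. So $H_{n+1}\to H_n$ is onto, with kernel $I^nH_{n+1}$. The module $H_1=H^0(Z,j_*\sEnd\,\W^\circ)$ is finite. Since $R$ is complete, $\hat H=\varprojlim H_n$ is a finite $R$-module with $\hat H/I^n\hat H=H_n$.

Let $\p\in U$. The theorem on formal functions over $R_\p$ identifies the $I$-adic completion of $H_\p$ with $\varprojlim(H_n)_\p$, which is the $I$-adic completion of $\hat H_\p$. Completion is faithfully flat, so $H\to\hat H$ is an isomorphism at $\p$. It is thus an isomorphism outside a closed set $B$ disjoint from $U$, and $B$ is thin by Lemma \ref{thin}.

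Lift the identity of $\W^\circ$ from $H_1$ to $\hat H$. This gives a section of $\mathcal H$ away from $f^{-1}(B)$, which extends to $Y$ because $\mathcal H$ is reflexive. We obtain a map $\phi:\F\to\F'$ restricting to the identity on $Z^\circ$. By Nakayama's lemma, $\phi$ is an isomorphism at each point of $Z^\circ$. The locus where it is not an isomorphism therefore has thin image in $X$, and so has codimension at least two in $Y$. Both sheaves are reflexive, so $\phi$ is an isomorphism.
\end{proof}

\section{Local results}
\subsection{Reflexive pullback}
For reflexive modules $N,N'$ we have
\begin{equation}\label{hom}
\Hom_R(N,N')=\Hom_Y(\V_N,\V_{N'}).
\end{equation}
One map is functoriality. Its inverse is restriction to the open set over which $f$ is an isomorphism, whose complement in $X$ has codimension at least two. Over points of codimension two, Theorem \ref{pullback} is the theory of full sheaves of Artin and Verdier \cite{AV}:

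\begin{lm}\label{codim2}
For every reflexive module $N$ there is a thin set $B$ such that, over $X\setminus B$, the sheaf $\V_N$ is locally free and $R^1f_*\sEnd\,\V_N=0$.
\end{lm}
\begin{proof}
Both conditions are open on $X$, and they hold at primes of height at most one. Localize at a prime of height two. Then $Y$ is a regular surface, so $\V=\V_N$ is locally free. Generators of $N$ give a map $\oo^n\to\V$ whose cokernel is supported at finitely many closed points. Hence $H^1(\V)=0$. Also $H^0(\V)=N$, which is now MCM, so $H^1(\V^\vee)=0$ by (\ref{duality}). Tensoring $\oo^n\to\V$ with $\V^\vee$ gives $H^1(\sEnd\,\V)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pullback}]
Put $\V=\V_N$ and $\Lambda=\End_R(N)$, so that $\End(\V)=\Lambda$ by (\ref{hom}). We first show that $\V$ is a pretilting bundle. For $d=2$ this is Lemma \ref{codim2}. For $d\ge3$, take $B$ as in that lemma and choose the slice so that $B\cap U=\emptyset$.

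Let $\W^\circ$ be the vector bundle $\V|_{Z^\circ}$. Over $X\setminus B$ we have $Rf_*\sEnd\,\V=\Lambda$. Tensoring with the Koszul complex gives $Rf_*\sEnd\,\W^\circ=\Lambda/I\Lambda$ over $U$. Since $\Lambda$ is MCM, $\Lambda/I\Lambda$ has depth three, and so
$$H^1(Z^\circ,\sEnd\,\W^\circ)=H^2_\m(\Lambda/I\Lambda)=0.$$
As $Y$ is $\mathbb Q$-factorial, some reflexive power of $\det\V$ is a line bundle. By Lemma \ref{extend}, $\W^\circ$ extends to a pretilting bundle $\W$ on $Z$.

The obstructions to lifting $\W$ through the $I$-adic thickenings of $Z$ lie in sums of copies of $H^2(Z,\sEnd\,\W)=0$. By Grothendieck's existence theorem, $\W$ lifts to a vector bundle $\tilde\V$ on $Y$. We have $H^1(\sEnd\,\tilde\V)\otimes R/I=H^1(\sEnd\,\W)=0$, so $\tilde\V$ is pretilting. Lemma \ref{lefschetz} gives $\V\cong\tilde\V$.

Suppose that $\V$ is tilting and $N\oplus N'$ is modifying. We have just seen that $\V\oplus\V_{N'}$ is pretilting, so $\V_{N'}\in\add\V$ by Lemma \ref{tilt}. Hence $N'\in\add N$ by (\ref{hom}), and $N$ is maximal.

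Conversely, suppose $N$ is maximal. Complete $\V$ to a tilting bundle $\V\oplus\B$ and put $N'=(f_*\B)^{**}$. The map $\End(\V\oplus\B)\to\End_R(N\oplus N')$ is an isomorphism in codimension one between reflexive modules, so it is an isomorphism. Thus $N\oplus N'$ is modifying, and $N'\in\add N$. The same isomorphism then gives $\B\in\add\V$, so $\V$ is tilting.
\end{proof}

We note one example. The module $M=f_*\PP$ is a summand of $\End(\PP)$, so it is MCM. As $\PP$ is globally generated, it is the quotient of $f^*M$ by its torsion, and so $\PP=\V_M$. By (\ref{hom}) and Theorem \ref{pullback}, $M$ is maximal modifying.

\begin{proof}[Proof of Corollary \ref{mma}]
By Theorem \ref{pullback}, $D^b(Y)\simeq D^b(\Lambda)$ for every minimal model $Y$ and every maximal modification algebra $\Lambda$. Both kinds of object exist. The equivalence matches perfect complexes, so $Y$ is regular if and only if $\Lambda$ has finite global dimension. Finally, crepant resolutions are minimal models, and NCCRs are maximal modification algebras.
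\end{proof}

\subsection{The tilting bimodule}
The equivalence between two maximal modification algebras found above depends on $Y$. We now remove this dependence.

\begin{proof}[Proof of Theorem \ref{bimodule}]
Put $\V=\V_N$, $\V'=\V_{N'}$, $\Lambda=\End_R(N)$ and
$$T=\Hom_R(N,N')=\Hom(\V,\V').$$
Both bundles are tilting. We have $\End_\Lambda(T)=\End_R(N')$, since the two sides are reflexive and agree in codimension one. Take the thin set $B$ of Lemma \ref{codim2} for $N\oplus N'$. By Lemma \ref{tilt}, $\V'$ lies in $\add\V$ over each local ring of $X\setminus B$, and $T$ is projective there.

\emph{Step 1: a resolution on the slice.} If $d=2$ then $T$ is projective, and we pass to Step 3. Otherwise choose the slice so that $B\cap U=\emptyset$. Let $\W,\W'$ be the restrictions of $\V,\V'$ to $Z$. Their endomorphism algebras have depth three, so
$$\Ext^1_{Z^\circ}(\W,\W)=\Ext^1_{Z^\circ}(\W',\W')=0.$$
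The module $\Hom_Z(\W,\W')$ equals its module of sections over $U$, so it has depth at least two. Choose generators for it. They define a map $\W^n\to\W'$ and an exact sequence
$$0\to K\to\End(\W)^n\to\Hom_Z(\W,\W')\to0,$$
in which $K$ is MCM over $R/I$. So is its $R/I$-dual $K^*$.

Locally over $U$ the map $\W^n\to\W'$ is a split surjection, because there $\W'\in\add\W$. Let $\K^\circ$ be its kernel on $Z^\circ$. Over $U$ we have $Rf_*\sHom(\W,\K^\circ)=K$, and hence $Rf_*\sHom(\K^\circ,\W)=K^*$ by (\ref{duality}). Taking all $\Ext$ groups on $Z^\circ$, we get
$$\Ext^1(\W,\K^\circ)=H^2_\m(K)=0,\qquad\Ext^1(\K^\circ,\W)=H^2_\m(K^*)=0.$$
The sequence $0\to\K^\circ\to\W^n\to\W'\to0$ now gives two injections
$$\Ext^1(\K^\circ,\K^\circ)\hookrightarrow\Ext^2(\W',\K^\circ)\hookrightarrow\Ext^2(\W',\W^n).$$
By naturality of the connecting map, the composite factors through $\Ext^1(\K^\circ,\W^n)=0$. So $\Ext^1(\K^\circ,\K^\circ)=0$. The same sequence shows that $\det\K^\circ$ extends to a line bundle on $Z$.

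By Lemma \ref{extend}, $\W\oplus\K^\circ$ extends to a pretilting bundle $\W\oplus\K$ on $Z$. As $\W$ is tilting, $\K\in\add\W$.

\emph{Step 2: lifting.} Since $\End(\W)=\Lambda/I\Lambda$ and $\Lambda$ is complete, the map $\K\to\W^n$ lifts to a map $\partial:\V_1\to\V^n$ with $\V_1\in\add\V$. Along $Z^\circ$ it is the inclusion of a subbundle. It is therefore injective, and it is the inclusion of a subbundle away from the preimage of a thin set $B'$. Its cokernel restricts to $\W'$ on $Z^\circ$, so by Lemma \ref{lefschetz} the double dual of the cokernel is $\V'$.

Define $\tilde T$ by the exact sequence
$$0\to\Hom(\V,\V_1)\xrightarrow{\partial}\Lambda^n\to\tilde T\to0.$$
Then $\tilde T\cong T$ as $\Lambda$-modules over $X\setminus B'$. The first two terms are MCM, so $\tilde T$ has depth at least two at every prime of $B'$. The same holds for the reflexive module $T$. Hence $T\cong\tilde T$ has projective dimension at most one.

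\emph{Step 3: $T$ is tilting.} Here we argue as in \cite{IR,IW1}. A projective resolution $P_1\to P_0$ of $T$ gives an exact sequence
$$0\to\End_R(N')\to\Hom_\Lambda(P_0,T)\to\Hom_\Lambda(P_1,T)\to\Ext^1_\Lambda(T,T)\to0.$$
Suppose the last term is nonzero, and localize at a minimal prime of its support. This prime lies in $B$. So the first term has depth at least three, and the middle terms have depth at least two. The last term then has positive depth, although it has finite length. Hence $\Ext^1_\Lambda(T,T)=0$.

By Bongartz's construction, $T$ is a summand of a tilting module. Over the complete ring $R$, the number of non-isomorphic indecomposable summands of a tilting object is the rank of $K_0$ of the perfect category. This rank is the same for $\Lambda$ and $Y$. Since $\End_\Lambda(T)=\End(\V')$ and $\V'$ is tilting, $T$ already has that many summands. So $T$ is tilting.
\end{proof}

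\section{Global equivalences}\label{sec:global}
From now on $X$ is a cDV variety. We prove Theorem \ref{global}.

\begin{proof}
Write $R=\hat\oo_{X,x}$ for a closed point $x$. A crepant resolution of $X$ pulls back to a regular crepant model of $R$, which is a minimal model. An NCCR pulls back to an NCCR. Reflexive pullback and closure of the graph commute with this base change. In particular, in case (2), Theorem \ref{pullback} shows that $\V$ is a vector bundle with $Rf_*\sEnd\,\V=\A$.

In each case we have an adjoint pair of functors:
\begin{gather*}
Rq_*Lq'^*\ \dashv\ Rq'_*q^!,\qquad
f^{-1}(-)\otimes^L_{f^{-1}\A}\V\ \dashv\ Rf_*\sHom(\V,-),\\
-\otimes^L_{\A'}\sHom(\N,\N')\ \dashv\ R\sHom_\A(\sHom(\N,\N'),-).
\end{gather*}
They preserve bounded coherent complexes, because $Y,Y'$ are smooth and $\A,\A'$ have finite global dimension. They commute with flat base change on $X$. So the cones of the unit and counit vanish once they vanish over every $R$. Cases (2) and (3) now follow from Theorems \ref{pullback} and \ref{bimodule}.

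For (1), work over $R$. Let $\PP,\PP'$ be Van den Bergh's bundles on $Y,Y'$, with modules of sections $M,M'$. The fibres of $Y\times_RY'\to Y$ have dimension at most one, and $W$ is closed in $Y\times_RY'$. So for any vector bundle $\G$ on $Y'$, the sheaf $R^1q_*q'^*\G$ is a quotient of $\oo_Y\otimes_RH^1(Y',\G)$. Also $q_*\oo_W=\oo_Y$, since $Y$ is normal.

Generators of $M'$ give an exact sequence $0\to\G\to\oo^n\to\PP'\to0$, and $H^1$ vanishes on all three terms. Applying $Rq_*q'^*$ shows that
$$\T=Rq_*q'^*\PP'$$
is a sheaf generated by $M'$. It is torsion-free, so it is the quotient of $f^*M'$ by its torsion. Its module of sections is $M'$, because $M'$ is reflexive. The bundle $\PP$ has the same description in terms of $M$. It follows that $\Hom(\PP,\T)=\Hom_R(M,M')$.

Since $\T$ is globally generated and $H^1(\PP^\vee)=0$, we have $\Ext^1(\PP,\T)=0$. Thus
$$R\Hom(\PP,Rq_*q'^*\PP')=\Hom_R(M,M').$$
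This identification respects the actions of $\End_R(M)$ and $\End_R(M')$, as one checks at the generic point. Both $M$ and $M'$ are maximal modifying. By Theorem \ref{bimodule}, $Rq_*Lq'^*$ takes the tilting bundle $\PP'$ to a tilting object, and it is bijective on endomorphisms. It is therefore an equivalence.
\end{proof}

\subsection{Non-projective toric resolutions}
Here is a supply of resolutions for which the lack of a projectivity hypothesis matters. Let $\Delta$ be a unimodular triangulation of a lattice polytope. Let $X$ be the toric variety whose fan is made of the cones over the prisms $\sigma\times[0,1]$, for $\sigma\in\Delta$, and their faces. Its charts are the hypersurfaces $uv=x_1\cdots x_m$, so it is cDV.

Orient the edges of $\Delta$ so that no simplex contains a directed cycle. This orders the vertices of each simplex, and the resulting staircase triangulations of the prisms fit together to give a crepant resolution $Y\to X$. Suppose $h$ is a height function defining a relatively ample divisor. Then $h(w,1)-h(w,0)$ is strictly monotone in the vertex $w$ along oriented edges. So $Y$ is not projective over $X$ if the orientation has a directed cycle.

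Santos \cite{Sa} used triangulations of this kind to construct disconnected flip graphs. By Theorem \ref{global}, the derived category of $Y$ does not depend on the orientation.

\end{document}
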